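\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\ur}{Ur}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\def\P{\mathbb{P}}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\V{\mathcal{V}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\halfline}{\vskip6pt}

\title[Chains of reflections and unirulings of hypersurfaces]{Chains of reflections and the degrees of unirulings of hypersurfaces of arbitrary dimension}
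\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a very general complex hypersurface of degree $d\ge 6$ and of any dimension. We prove that every uniruling of $X$, hence every unirational parametrization, has degree divisible by each of the integers $1,\dots,d-1$. When the dimension is large, no other prime divides the degrees of all unirulings. The same divisibility holds for very general sections of degree $d\ge4$ of any non-linear projective variety. The obstruction comes from a cyclic group acting with a long chain of nested fixed divisors.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A smooth hypersurface $X\subset\P^{N+1}$ of degree $d\le N$ is covered by lines, and it is unirational when $N$ is large with respect to $d$ \cite{HMP}. One way to measure how far $X$ is from being rational is to ask which degrees can occur for a dominant, generically finite map $Y\times\P^1\dashrightarrow X$. Such a map is called a \emph{uniruling}, and we write $\ur(X)$ for the greatest common divisor of the degrees of all unirulings. Lines show that $\ur(X)$ divides $d!$. The problem considered here is to decide which primes divide $\ur(X)$ when $X$ is very general.

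The first result is due to Koll\'ar \cite{Kollar95}, who proved that a prime $p$ divides $\ur(X)$ if $d\ge p\lceil (N+3)/(p+1)\rceil$. Later work concentrated on the torsion order of the diagonal, which divides the degree of every unirational parametrization; see Chatzistamatiou and Levine \cite{CL}. Schreieder \cite{Sch19}, \cite{Sch21} proved that the torsion order is divisible by every integer $e\le d-\log_2N$. Lange and Schreieder \cite{LS} improved this bound, and Lange and Zhang \cite{LZ} treated complete intersections. For fixed $d$, these statements become empty as $N$ grows. Recently Hotchkiss \cite{Hotchkiss} removed the dependence on $N$ for $e=2$ and $d\ge5$, and B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ} did the same for quartics. Related measures of the distance from being ruled are studied in \cite{CS} and \cite{Fiammengo}.

Our main result, Theorem~\ref{thm:main}, has no dependence on the dimension and reaches every $e\le d-1$. It says that a very general hypersurface of degree $d\ge6$ satisfies
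\begin{equation}\label{eq:main}
  \lcm(1,2,\dots,d-1)\ \big|\ \ur(X).
\end{equation}
We list some consequences and extensions.

\halfline\noindent\textbf{The prime divisors of $\ur(X)$.} If $N$ is large, then $\ur(X)$ divides $(d-1)!$. So its prime divisors are exactly the primes smaller than $d$, and the problem is settled in that range. The same answer holds for every $N\ge d$ when $d$ is composite (Theorem~\ref{thm:primes}).

\halfline\noindent\textbf{Sections of arbitrary varieties.} Relation (\ref{eq:main}) holds for a very general section of degree $d\ge4$ of any projective variety other than a linear space. In particular it applies to complete intersections.

\halfline\noindent\textbf{Fibrations and parametrizations.} Let $p$ be the largest prime smaller than $d$. Then $X$ is not birational to a fibration in smooth complete intersections covered by lines whose equations all have degree smaller than $p$ (Corollary~\ref{cor:fibrations}). Moreover, $\lcm(1,\dots,d-1)$ divides the degree of every generically finite dominant map to $X$ that factors through a rational variety of any dimension (Proposition~\ref{prop:stable}).

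\halfline
The proof has two parts. The first produces, for all $e\ge 2$ and $n\ge1$, an $n$-dimensional hypersurface over $\C((t))$ all of whose unirulings have degree divisible by $e$. It is the twist of a complex hypersurface on which a cyclic group acts with a chain of nested fixed divisors, ending in a curve of genus one. An argument from Smith theory carries an invariant relation satisfied by the diagonal down this chain. For surfaces, a fixed curve of positive genus is a classical obstruction to linearization, and it obstructs stable linearization by Bogomolov and Prokhorov \cite{BP}. The second part degenerates $X$ to a family of such hypersurfaces over a curve of positive genus, where rational curves must lie in the fibres. This degeneration combines a rescaling of coordinates with Mori's construction \cite{Mori}, also used in \cite{Kollar95}. As in \cite{LS}, only an affine part of the special fibre matters.

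In \S\ref{sec:prelim} we collect the facts we need on unirulings. The obstruction is constructed in \S\ref{sec:chains}, and the degeneration in \S\ref{sec:sections}. Upper bounds and applications are given in \S\ref{sec:hyp}, and \S\ref{sec:open} lists what remains open.

\section{Preliminaries and notation on unirulings}\label{sec:prelim}

All fields have characteristic zero. A \emph{variety} is an integral separated scheme of finite type over a field.

\subsection{The uniruling index}

\begin{definition}[Uniruling index]
Let $V$ be a variety of dimension $n\ge1$ over a field $k$. A \emph{uniruling of degree $\delta$} of $V$ is a dominant rational map $Y\times\P^1\dashrightarrow V$ of degree $\delta$, where $Y$ is a $k$-variety of dimension $n-1$. Equivalently, it is a $k$-embedding $k(V)\subseteq L(\lambda)$ of degree $\delta$, where $L=k(Y)$ and $\lambda$ is transcendental over $L$. The \emph{uniruling index} $\ur(V)$ is the greatest common divisor of the degrees of all unirulings. It is $0$ if there are none.
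\end{definition}

\begin{lemma}\label{lem:fields}
If $V$ is geometrically integral and $k\subseteq k'$ is a field extension, then $\ur(V_{k'})$ divides $\ur(V)$. Equality holds if both fields are algebraically closed.
\end{lemma}

\begin{proof}
Given a uniruling of degree $\delta$, the components of the reduced scheme $Y_{k'}$ give unirulings of $V_{k'}$ whose degrees add up to $\delta$. If both fields are algebraically closed, a uniruling over $k'$ spreads out over a $k$-variety. Its fibre over a general $k$-point is a uniruling of $V$ of the same degree.
\end{proof}

\begin{remark}\label{rem:verygeneral}
Let $Z\subseteq\P^M_\C$ be a variety of dimension at least $2$, defined over a countable subfield $k_0$. We call a section of $Z$ by a form of degree $d$ \emph{very general} if the coefficients of the form are algebraically independent over $k_0$. This excludes a countable union of proper closed sets of forms. The definition makes sense over every algebraically closed extension of $\C$. All such sections are base changes of the geometric generic section over $k_0$, which is integral by Bertini's theorem. By Lemma~\ref{lem:fields} they all have the same uniruling index.
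\end{remark}

\subsection{Specialization and fibrations}

We shall use the \emph{ruled residue theorem} \cite{Ohm}. Let $w$ be a valuation of $L(\lambda)$ with residue field $\kappa$, and let $\kappa_0$ be the residue field of $w|_L$. Then either $\kappa$ is algebraic over $\kappa_0$, or $\kappa$ is a simple transcendental extension of a finite extension of $\kappa_0$.

The next lemma is a version of Matsusaka's theorem \cite{Matsusaka} that keeps track of degrees; compare \cite{Kollar95}.

\begin{lemma}\label{lem:special}
Let $\V$ be a separated scheme of finite type over $\C[[s]]$ whose geometric generic fibre $\overline V$ is integral. Let $D$ be an irreducible component of the special fibre. Assume that $\V$ is smooth of relative dimension $N\ge1$ at the generic point of $D$. Then $\ur(D)$ divides $\ur(\overline V)$.
\end{lemma}

\begin{proof}
Take a uniruling of $\overline V$ of degree $\delta$. Replacing $s$ by one of its roots preserves the hypotheses, so we may assume that the uniruling is defined over $K=\C((s))$. It is then an extension $K(V)\subseteq L(\lambda)$ of degree $\delta$, where $V=\V_K$.

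The local ring of $\V$ at the generic point of $D$ is a discrete valuation ring with fraction field $K(V)$ and residue field $\C(D)$. Let $w_i$ be the extensions of its valuation to $L(\lambda)$, with ramification indices $r_i$ and residue degrees $f_i$. Then $\delta=\sum_ir_if_i$. The residue field of $w_i$ has transcendence degree $N$ over $\C$. That of $w_i|_L$ has transcendence degree at most $N-1$, the transcendence degree of $L$ over $K$. By the ruled residue theorem, $D$ has a uniruling of degree $f_i$. So $\ur(D)$ divides each $f_i$, hence $\delta$.
\end{proof}

\begin{lemma}\label{lem:curve}
Let $D\dashrightarrow B$ be a dominant map from a complex variety of dimension at least $2$ to a curve of positive geometric genus. Put $K=\C(B)$, and let $D_K$ be the generic fibre, regarded as a variety over $K$. Then $\ur(D_K)$ divides $\ur(D)$.
\end{lemma}

\begin{proof}
A uniruling $\C(D)\subseteq L(\lambda)$ induces a rational map $\P^1_L\dashrightarrow B_L$. It is constant, since $B$ has positive genus. Hence $K\subseteq L$, and the same extension is a uniruling of $D_K$.
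\end{proof}

\subsection{Unirulings and the diagonal}

\begin{definition}[Negligible cycles]
Let $V$ be a geometrically integral variety of dimension $n$. An $n$-dimensional subvariety $W\subset V\times V$ is \emph{negligible} if at least one of the two projections $W\to V$ is not dominant. An $n$-cycle is negligible if all its components are.
\end{definition}

\begin{lemma}\label{lem:diagonal}
If $V$ has a uniruling of degree $\delta$, then $\delta\Delta_V$ is rationally equivalent on $V\times V$ to a negligible cycle.
\end{lemma}

\begin{proof}
The statement passes to open subsets, so we may assume that $V$ is proper. Put $E=L(\lambda)\supseteq k(V)$. The uniruling extends to a morphism $\P^1_L\to V$, which induces $\psi:\P^1_E\to V_E$. The $E$-points $\psi(\lambda)$ and $\psi(\infty)$ are rationally equivalent. Push this relation forward to $V_{k(V)}$.

The first point gives $\delta$ times the generic point of the diagonal. The second gives a multiple of a closed point whose image in $V$ has residue field contained in $L$. Since $L$ has transcendence degree $n-1$, that image is not the generic point of $V$. Now take closures in $V\times V$. As $\CH_0(V_{k(V)})$ is the direct limit of the groups $\CH_n(U\times V)$ over the dense open sets $U\subseteq V$, the relation holds on $V\times V$ up to a cycle supported on some $(V\setminus U)\times V$. That cycle is negligible too.
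\end{proof}

\section{An obstruction from chains of reflections}\label{sec:chains}

Fix integers $e\ge2$ and $n\ge1$. In this section cohomology is singular cohomology with coefficients in $\Z/e$, and $\cl$ denotes the cycle class with these coefficients.

\subsection{Chain hypersurfaces}

\begin{definition}[Chain hypersurfaces]
For $1\le j\le n$ put
\[
  \varphi_j=z_0^2+z_1^3+\sum_{i=2}^jz_{i-1}z_i^e,\qquad F_j=\{\varphi_j=-1\}\subset\A^{j+1}_\C .
\]
For $j\ge2$ we identify $F_{j-1}$ with the divisor $\{z_j=0\}$ of $F_j$.
\end{definition}

\begin{lemma}\label{lem:spheres}
The variety $F_j$ is smooth of dimension $j$ and has the homotopy type of a wedge of $j$-spheres.
\end{lemma}

\begin{proof}
The polynomial $\varphi_j$ is weighted homogeneous with positive weights. Consider a critical point. There $z_0=0$, and for $1\le i<j$ the equation $\partial\varphi_j/\partial z_i=0$ shows that $z_i=0$ implies $z_{i+1}=0$. Suppose that some coordinate is nonzero, and let $z_k$ be the last such coordinate. Then $z_1,\dots,z_k$ are all nonzero. So $\partial\varphi_j/\partial z_k$, which equals $3z_1^2$ or $ez_{k-1}z_k^{e-1}$, does not vanish. Thus the origin is the only critical point. The smooth hypersurface $F_j$ is then diffeomorphic to the Milnor fibre of an isolated singularity, and \cite[Thm.~6.5, Lem.~9.4]{Milnor} applies.
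\end{proof}

Put $q=e^{n-1}$ and define $a_0,\dots,a_n$ by
\begin{equation}\label{eq:weights}
  a_0=a_1=q,\qquad a_{j-1}+ea_j=2q\quad(2\le j\le n).
\end{equation}
For $j\ge1$ one has $a_j=e^{n-j}b_j$, where $b_1=1$ and $b_j=2e^{j-2}-b_{j-1}$. So the $a_j$ are integers. Since $b_2=1$ and $b_j\equiv-b_{j-1}\pmod e$ for $j\ge3$, every $b_j$ is prime to $e$.

Let $G=\mu_q$ act by $z_i\mapsto\zeta^{-a_i}z_i$. By (\ref{eq:weights}) it preserves each $F_j$, and we let it act diagonally on $F_j\times F_j$. For $2\le j\le n$, an element of $G$ of order $e^{n-j+1}$ fixes $z_0,\dots,z_{j-1}$ and multiplies $z_j$ by a primitive $e$-th root of unity. Hence:
\begin{itemize}
  \item[$(*)$] \emph{for $2\le j\le n$, every reflection $z_j\mapsto\omega z_j$ of $F_j$, with $\omega\in\mu_e$, is induced by an element of $G$.}
\end{itemize}

\begin{example}\label{ex:dP}
The curve $F_1$ is an elliptic curve with one point removed. For $e=3$ and $n=2$, the surface $F_2$ is an open subset of a del Pezzo surface of degree $2$, and $G=\mu_3$ fixes $F_1$ pointwise. This is the situation of \cite{BP}.
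\end{example}

\subsection{Descending invariant cycles along the chain}\label{ssec:descent}

Fix $j$ with $2\le j\le n$, and write
\[
  F=F_j,\qquad F'=F_{j-1},\qquad Y=F'\times F'\subset F\times F.
\]
Let $z,z'$ be the coordinate $z_j$ on the two factors of $F\times F$, so that $Y=\{z=z'=0\}$.

Let $\Theta$ be a $G$-invariant $j$-cycle on $F\times F$. Choose $c\in\C\setminus\{0,-1\}$ so that $\ell=z+cz'$ does not vanish identically on any component of $\Theta$ not contained in $Y$. For such a component $W$ write
\[
  \dv_W(\ell)=\partial W+\rho W,
\]
where $\partial W$ collects the components contained in $Y$. For $W\subseteq Y$ put $\partial W=\rho W=0$. Extend both operations linearly. The group $G$ preserves $Y$ and multiplies $\ell$ by scalars, so $\partial\Theta$ is a $G$-invariant $(j-1)$-cycle on $Y$.

\begin{lemma}\label{lem:smith}
If $\cl(\Theta)=0$ in $H^{2j}(F\times F)$, then $\cl(\partial\Theta)=0$ in $H^{2j-2}(Y)$.
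\end{lemma}

\begin{proof}
Let $\mu=\mu_e$ act on $F$ by scaling $z_j$, and diagonally on $F\times F$. By $(*)$, the cycle $\Theta$ is $\mu$-invariant. It therefore has a class
\[
  \theta\in H^{2j}_\mu(F\times F)
\]
in Borel equivariant cohomology. This is the ordinary class of the induced cycle on $(F\times F\times U)/\mu$, where $U=\C^k\setminus\{0\}$ carries the scalar action and $k$ is large \cite{EG}.

The group $\mu$ acts trivially on $Y$, and $Y$ has free integral homology. So
\[
  H^*_\mu(Y)=H^*(Y)\otimes H^*(B\mu).
\]
On the quotient above, $\ell$ and $z$ are sections of one line bundle, associated with a faithful character of $\mu$. Its Chern class $h$ generates $H^2(B\mu)\cong\Z/e$. We compute the component of $\theta|_Y$ in $H^{2j-2}(Y)\otimes h$ in two ways.

\emph{First computation.} Since $Y$ is the transversal zero locus of $\ell$ and $z$, restriction to $Y$ is intersection with the divisor of $\ell$ followed by intersection with the divisor of $z$. On a subvariety where the section vanishes identically, such an intersection is multiplication by $h$ \cite[\S2.3]{Fulton}. The function $z$ vanishes on $\partial\Theta$, and it vanishes identically on no component of $\rho\Theta$. If $\Theta_Y$ denotes the part of $\Theta$ contained in $Y$, we get
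\[
  \theta|_Y=\cl(\Theta_Y)\otimes h^2+\cl(\partial\Theta)\otimes h+\cl\bigl(\dv_{\rho\Theta}(z)\bigr)\otimes1 .
\]
The component we want is thus $\cl(\partial\Theta)\otimes h$.

\emph{Second computation.} Choose a point $o\in F'$, which is fixed by $\mu$. Put $F\vee F=(F\times o)\cup(o\times F)$ and
\[
  \theta'=\theta-p_1^*(\theta|_{F\times o})-p_2^*(\theta|_{o\times F})+\theta|_{(o,o)},
\]
where $p_1,p_2$ are the projections. The class $\theta'$ vanishes on $F\times o$ and on $o\times F$. Restriction to the fixed point $o$ is surjective in equivariant cohomology, so by Mayer--Vietoris $\theta'$ vanishes on $F\vee F$. Hence it lifts to $H^{2j}_\mu(F\times F,F\vee F)$.

By Lemma~\ref{lem:spheres}, the ordinary cohomology of this pair vanishes below degree $2j$, and in degree $2j$ it maps isomorphically onto $H^{2j}(F\times F)$. The spectral sequence of the Borel construction then shows that
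\[
  H^{2j}_\mu(F\times F,F\vee F)\longrightarrow H^{2j}(F\times F)
\]
is injective. Since $H^{2j}(F)=0$, the lift of $\theta'$ maps to $\cl(\Theta)=0$. Therefore $\theta'=0$, and $\theta$ is a sum of equivariant classes pulled back from the two factors. The coefficient of $h$ in $\theta|_Y$ then lies in
\[
  p_1^*H^{2j-2}(F')+p_2^*H^{2j-2}(F').
\]
This group is zero by Lemma~\ref{lem:spheres}, because $2j-2>j-1$.
\end{proof}

\begin{proposition}\label{prop:obstruction}
Let $1\le j\le n$, let $\delta\in\Z$, and let $\Gamma$ be a $G$-invariant negligible cycle on $F_j\times F_j$. If $\cl(\delta\Delta_{F_j}-\Gamma)=0$, then $e$ divides $\delta$.
\end{proposition}

\begin{proof}
We use induction on $j$. For $j=1$, a negligible curve is a fibre of one of the projections. Its class is pulled back from $H^2(F_1)=0$. Up to sign, the class of the diagonal in $H^1(F_1)\otimes H^1(F_1)$ is the intersection form of a once-punctured elliptic curve. This form is unimodular, so the class has order $e$. Hence $e\mid\delta$.

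Let $j\ge2$, and apply the construction above to $\Theta=\delta\Delta_F-\Gamma$. On the diagonal $\ell=(1+c)z$, so $\partial\Delta_F=\Delta_{F'}$. Write $\Gamma=\Gamma_0+\Gamma_1$, where $\Gamma_0$ collects the components contained in $F'\times F$ or in $F\times F'$. Both parts are $G$-invariant.

We claim that $\cl(\partial\Gamma_0)=0$. By symmetry it suffices to treat a component $W\subseteq F'\times F$ not contained in $Y$. Then $\partial W=\dv_W(z')$, so $\cl(\partial W)$ lies in the image of the restriction map
\[
  H^{2j-2}(F'\times F)\longrightarrow H^{2j-2}(Y)=H^{j-1}(F')\otimes H^{j-1}(F').
\]
This map is zero by the K\"unneth formula, since $H^{j-1}(F)=0$.

Next we claim that $\partial\Gamma_1$ is negligible on $F'\times F'$. Let $W$ be a component of $\Gamma_1$. By symmetry we may assume that the closure $T$ of $p_1(W)$ is not all of $F$. The variety $T$ is irreducible and not contained in $F'$, so $\dim(T\cap F')\le j-2$. The first projection maps the support of $\partial W$ into $T\cap F'$, which proves the claim.

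Lemma~\ref{lem:smith} now gives $\cl(\delta\Delta_{F'}-\partial\Gamma_1)=0$, with $\partial\Gamma_1$ negligible and $G$-invariant. By induction $e\mid\delta$.
\end{proof}

\subsection{A twisted form over Laurent series}

\begin{theorem}\label{thm:twist}
Let $K=\C((t))$, and let $V\subset\A^{n+1}_K$ be the hypersurface
\begin{equation}\label{eq:twist}
  u^2+t^{-1}y_1^3+t^2+\sum_{j=2}^ny_{j-1}y_j^e=0 .
\end{equation}
Then $V$ is smooth and geometrically integral, and $e$ divides $\ur(V)$.
\end{theorem}

\begin{proof}
Let $K'=\C((\tau))$ with $\tau^q=t$. Substitute $u=\tau^{a_0}z_0$ and $y_j=\tau^{a_j}z_j$. By (\ref{eq:weights}), the left side of (\ref{eq:twist}) becomes $t^2(\varphi_n+1)$. So $V_{K'}\cong(F_n)_{K'}$, which gives the first assertion.

The Galois group of $K'/K$ is $G$, acting by $\tau\mapsto\zeta\tau$. It fixes $u$ and the $y_j$, so it sends $z_i$ to $\zeta^{-a_i}z_i$. The Galois action on $(V\times V)_{K'}$ therefore extends to
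\[
  F_n\times F_n\times\Spec\C[[\tau]],
\]
and on the special fibre it is the diagonal action considered above.

Suppose that $V$ has a uniruling of degree $\delta$. By Lemma~\ref{lem:diagonal}, $\delta\Delta_V$ is rationally equivalent to a negligible cycle $\Gamma_K$ defined over $K$. Its base change to $K'$ is Galois invariant. Take the closure of this base change in the scheme above, and intersect with the special fibre. The result is a $G$-invariant $n$-cycle $\Gamma$ on $F_n\times F_n$.

The cycle $\Gamma$ is negligible. Indeed, if $T\subset(F_n)_{K'}$ is a subvariety of dimension less than $n$, then the special fibre of its closure also has dimension less than $n$. Specialization respects rational equivalence \cite[\S20.3]{Fulton}, so $\Gamma$ is rationally equivalent to $\delta\Delta_{F_n}$. Proposition~\ref{prop:obstruction} gives $e\mid\delta$.
\end{proof}

\section{Very general sections of projective varieties}\label{sec:sections}

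\begin{theorem}\label{thm:main}
Let $Z\subseteq\P^M_\C$ be a projective variety of dimension $N+1\ge3$. Assume that $d\ge6$, or that $d\ge4$ and $Z$ is not a linear space. Let $X$ be a very general section of $Z$ by a form of degree $d$. Then the degree of every uniruling of $X$ is divisible by $\lcm(1,2,\dots,d-1)$.
\end{theorem}

\begin{proof}
Fix $e$ with $2\le e\le d-1$. We show that $e$ divides $\ur(X)$. Put $n=N-1$. Put $m=3$ if $Z$ is a linear space and $m=2$ otherwise, so that
\[
  2m\le d\qquad\text{and}\qquad(m-1)\deg Z\ge2 .
\]

\emph{Step I: a curve of positive genus.} Choose general linear forms $l_1,\dots,l_n$ and a general form $g$ of degree $m$. By Bertini's theorem
\[
  B=Z\cap\{l_1=\dots=l_n=g=0\}
\]
is an integral curve. At its generic point $Z$ is smooth and the intersection is transversal.

Let $S$ be a resolution of the integral surface $Z\cap\{l_1=\dots=l_n=0\}$, and let $H$ be the pull-back of the hyperplane class. Then $H^2=\deg Z$. The pull-back of a general hyperplane is a smooth irreducible curve, so adjunction gives $H^2+K_S\cdot H\ge-2$. The normalization of $B$ is a smooth member of $|mH|$. Its genus $\gamma$ satisfies
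\[
  2\gamma-2=m^2H^2+mK_S\cdot H\ge m\bigl((m-1)H^2-2\bigr)\ge0 .
\]
So $\gamma\ge1$, and in particular $B$ is not a line.

Let $P$ be a general point of $B$. It is smooth and is not an inflection point. Hence there are linear forms $x_0,x_1,x_2$ whose orders of vanishing on $B$ at $P$ are $1,0,2$, respectively. Let $Z^\circ$ be the part of $Z$ in the affine chart $x_0=1$, and regard all forms as polynomials on this chart. The affine linear functions $\xi=x_1/x_0$ and $\eta=x_2/x_0$ satisfy
\begin{equation}\label{eq:orders}
  \ord_P(\xi)=-1,\qquad\ord_P(\eta)=1 .
\end{equation}

\emph{Step II: a fibration over $B$.} Put
\[
  \Phi(u,y_1,\dots,y_n)=u^2+\xi y_1^3+\eta^2+\sum_{j=2}^ny_{j-1}y_j^e .
\]
Let $K=\C(B)$, and let $D_K\subset\A^{n+1}_K$ be the hypersurface $\Phi=0$. By (\ref{eq:orders}), the completion of $K$ at $P$ is $\C((t))$ with $t=\eta$, and $t\xi$ is a unit of $\C[[t]]$. Such units have roots of every order. Rescaling $y_1,y_2,\dots,y_n$ in turn by units therefore identifies the base change of $D_K$ to $\C((t))$ with the hypersurface (\ref{eq:twist}).

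By Theorem~\ref{thm:twist} and Lemma~\ref{lem:fields}, $D_K$ is smooth and geometrically integral, and $e\mid\ur(D_K)$. Let $D$ be the closure of $D_K$ in $(B\cap Z^\circ)\times\A^{n+1}$. It is a complex variety of dimension $N$, and Lemma~\ref{lem:curve} gives
\begin{equation}\label{eq:D}
  e\mid\ur(D).
\end{equation}

\emph{Step III: the degeneration.} Let $\Psi$ be a polynomial of degree $d$ on the chart $x_0=1$ whose coefficients lie in $\C[[s]]$ and are algebraically independent over $\C(s)$. Define $\V\subset Z^\circ\times\A^{n+1}\times\Spec\C[[s]]$ by the equations
\[
  g=su,\qquad l_j=sy_j\quad(1\le j\le n),\qquad\Phi(u,y_1,\dots,y_n)+s\Psi=0 .
\]
Setting $s=0$ shows that $D$ is a component of the special fibre. At the generic point of $D$, the variety $Z^\circ$ is smooth, the differentials of $g,l_1,\dots,l_n$ along $Z^\circ$ are independent, and the differential of $\Phi$ along $\A^{n+1}$ is nonzero. By the Jacobian criterion, $\V$ is smooth over $\C[[s]]$ there, of relative dimension $N$.

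On the generic fibre we can eliminate $u$ and the $y_j$. That fibre is then the section of $Z^\circ$ by the polynomial
\begin{equation}\label{eq:family}
  \frac{g^2}{s^2}+\frac{\xi\,l_1^3}{s^3}+\eta^2+\frac1{s^{e+1}}\sum_{j=2}^nl_{j-1}l_j^e+s\Psi .
\end{equation}
Its first four terms have degrees at most $2m$, $4$, $2$ and $e+1$, none of which exceeds $d$. So (\ref{eq:family}) is a polynomial of degree $d$ whose coefficients are algebraically independent over $\C$. The geometric generic fibre $\overline V$ of $\V$ is thus a dense open subset of a very general section of $Z$. By Remark~\ref{rem:verygeneral} it is integral and $\ur(\overline V)=\ur(X)$. Lemma~\ref{lem:special} and (\ref{eq:D}) give $e\mid\ur(X)$.
\end{proof}

\begin{example}\label{ex:sextic}
Let $Z=\P^{N+1}$, with affine coordinates $\xi,\eta,l_1,\dots,l_{N-1}$. One may take $g=\xi^2\eta+\eta^3-\xi$. Then $B$ is the smooth plane cubic $x_1^2x_2+x_2^3=x_0^2x_1$, and (\ref{eq:orders}) holds at $P=(0:1:0)$. For $d=6$, the families (\ref{eq:family}) with $e=3,4,5$ show that every uniruling of a very general sextic has degree divisible by $60$.
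\end{example}

\section{Hypersurfaces of degree $d\ge6$ in $\P^{N+1}$}\label{sec:hyp}

\subsection{Upper bounds and prime divisors}

The following bound is the standard count of lines through a point.

\begin{lemma}\label{lem:lines}
Let $V\subset\P^r_k$ be a smooth complete intersection of multidegree $(c_1,\dots,c_a)$ with $\sum_ic_i\le r-1$. Then $\ur(V)$ divides $\prod_ic_i!$.
\end{lemma}

\begin{proof}
The lines of $V$ through its generic point form a subscheme $\Sigma\subseteq\P^{r-1}_{k(V)}$. It is cut out by equations of degrees $1,\dots,c_i$ for each $i$, so it is nonempty. These lines are free \cite[II.3.11]{KollarBook}. Hence $\Sigma$ is smooth of the expected dimension $b=r-1-\sum_ic_i$, and it has degree $\prod_ic_i!$.

Let $Y$ be the section of the Fano scheme of lines of $V$ by $b$ general Pl\"ucker hyperplanes defined over $k$. They restrict to hyperplanes of $\P^{r-1}_{k(V)}$. By Bertini's theorem, the universal line over $Y$ has a finite reduced fibre of degree $\prod_ic_i!$ over the generic point of $V$. Each point of this fibre is the generic point of the universal line over a component of $Y$, so it defines a uniruling. The degrees of these unirulings add up to $\prod_ic_i!$.
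\end{proof}

\begin{theorem}\label{thm:primes}
Let $X\subset\P^{N+1}_\C$ be a very general hypersurface of degree $d$, with $6\le d\le N$. Then
\[
  \lcm(1,\dots,d-1)\ \big|\ \ur(X)\ \big|\ d!\,.
\]
If moreover
\begin{equation}\label{eq:large}
  d\,(N+2-d)\ge\binom{2d-1}{d},
\end{equation}
then $\ur(X)$ divides $(d-1)!$. In particular, if $d$ is composite or if \eqref{eq:large} holds, a prime $p$ divides the degree of every uniruling of $X$ if and only if $p<d$.
\end{theorem}

\begin{proof}
The first assertion follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:lines}.

A hypersurface of degree $d\ge3$ in $\P^{N+1}$ contains a $k$-plane whenever $(k+1)(N+1-k)\ge\binom{k+d}{d}$ \cite{DM}. So under (\ref{eq:large}), $X$ contains a linear space $\Lambda$ of dimension $d-1$. Projection from $\Lambda$ defines a morphism from the blow-up of $X$ along $\Lambda$, which is smooth, to $\P^{N+1-d}$. Its generic fibre is a smooth hypersurface of degree $d-1$ in $\P^d$. Every uniruling of this fibre is a uniruling of $X$ of the same degree. Lemma~\ref{lem:lines} then gives $\ur(X)\mid(d-1)!$.
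\end{proof}

\begin{example}[Example~\ref{ex:sextic} continued]
For $d=6$, condition (\ref{eq:large}) reads $N\ge81$. A very general sextic of dimension at least $81$ therefore has uniruling index $60$ or $120$.
\end{example}

\subsection{Fibrations}

\begin{corollary}\label{cor:fibrations}
Let $X$ be as in Theorem~\ref{thm:main}, and let $p$ be the largest prime smaller than $d$. Then $X$ is not birational to a conic bundle. If $X$ is birational to a fibration whose generic fibre is a complete intersection as in Lemma~\ref{lem:lines}, then some $c_i$ is at least $p$.
\end{corollary}

\begin{proof}
The prime $p\ge3$ divides $\ur(X)$, which in turn divides the uniruling index of the generic fibre of any fibration birational to $X$. The latter index divides $2$ for a conic, and divides $\prod_ic_i!$ for a complete intersection as in Lemma~\ref{lem:lines}.
\end{proof}

\begin{remark}
For hypersurfaces of degree $d=p+1$ satisfying (\ref{eq:large}), the bound $c_i\ge p$ is attained by the projection from $\Lambda$.
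\end{remark}

\subsection{Maps factoring through rational varieties}

A unirational parametrization $\P^N\dashrightarrow X$ is a uniruling, so Theorem~\ref{thm:main} applies to it directly. The divisibility persists if the rational variety is allowed to have larger dimension.

\begin{proposition}\label{prop:stable}
Let $X$ and $X'$ be complex varieties of dimension $N\ge1$. Let $\alpha:X'\dashrightarrow\A^k$ and $\beta:\A^k\dashrightarrow X$ be rational maps such that $\beta\circ\alpha$ is defined and dominant, of degree $\delta$. Then $\ur(X)$ divides $\delta$.
\end{proposition}

\begin{proof}
Choose a point $a$ at which $\beta$ is defined, and consider
\[
  X'\times\A^1\dashrightarrow X\times\A^1,\qquad(x,\lambda)\longmapsto\bigl(\beta((1-\lambda)\alpha(x)+\lambda a),\ \lambda\bigr).
\]
This map is defined at the generic points of the fibres $\lambda=0$ and $\lambda=1$. It restricts to $\beta\circ\alpha$ on the first and is constant on the second. The closure of its image is irreducible and strictly contains $X\times\{0\}$, so the map is dominant. It gives a finite extension $\C(X)(\lambda)\subseteq\C(X')(\lambda)$, say of degree $\nu$.

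For $c\in\{0,1\}$, let $v_c$ be the order of vanishing along $\lambda=c$ on the smaller field. Let $w$ be an extension of $v_c$ to the larger one. If $w$ is nontrivial on $\C(X')$, the residue field of $w|_{\C(X')}$ has transcendence degree less than $N$. By the ruled residue theorem, the residue degree of $w$ is then the degree of a uniruling of $X$.

If $w$ is trivial on $\C(X')$, it is the order of vanishing along $\lambda=c$ on $X'\times\A^1$. For $c=0$ this valuation extends $v_0$, with ramification index $1$ and residue degree $\delta$. For $c=1$ it does not extend $v_1$, because its centre on $X\times\A^1$ is a point. Summing over the extensions of $v_0$ gives $\nu\equiv\delta$ modulo $\ur(X)$. Summing over those of $v_1$ gives $\nu\equiv0$.
\end{proof}

In the terminology of \cite{Merkurjev}, a variety $X$ as in Theorem~\ref{thm:main} is therefore not $p$-retract rational for any prime $p<d$.

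\section{Further remarks and open problems}\label{sec:open}

We close with three questions that the argument does not answer.

\begin{enumerate}
  \item \emph{Quartics and quintics.} For $Z=\P^{N+1}$ the bound $d\ge6$ comes from the square of the plane cubic in (\ref{eq:family}). We do not know whether $3$ divides the uniruling index of very general quartic and quintic hypersurfaces of every dimension.
  \item \emph{The exact value.} Theorem~\ref{thm:primes} determines the prime divisors of $\ur(X)$, but in general not their multiplicities. It also leaves open whether a prime degree $d$ divides $\ur(X)$ when (\ref{eq:large}) fails.
  \item \emph{Torsion orders.} Lemma~\ref{lem:curve} uses that rational curves are contracted by a map to a curve of positive genus. Rational equivalence of zero-cycles involves curves of any genus, so our proof gives no lower bound for the torsion order of \cite{CL} and \cite{Sch21}. Is that order also divisible by $\lcm(1,\dots,d-1)$ in every dimension?
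\end{enumerate}

\begin{thebibliography}{99}

\bibitem{BP} F.~Bogomolov and Yu.~Prokhorov, On stable conjugacy of finite subgroups of the plane Cremona group, I. \emph{Cent. Eur. J. Math.} 11 (2013), 2099--2105.

\bibitem{BBPZ} C.~B\"ohning, H.-C.~Graf von Bothmer, A.~Pirutka and Z.~Zhang, Stable irrationality of quartic hypersurfaces. arXiv:2611.15702.

\bibitem{CL} A.~Chatzistamatiou and M.~Levine, Torsion orders of complete intersections. \emph{Algebra Number Theory} 11 (2017), 1779--1835.

\bibitem{CS} N.~Chen and D.~Stapleton, Fano hypersurfaces with arbitrarily large degrees of irrationality. \emph{Forum Math. Sigma} 8 (2020).

\bibitem{DM} O.~Debarre and L.~Manivel, Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection compl\`ete. \emph{Math. Ann.} 312 (1998), 549--574.

\bibitem{EG} D.~Edidin and W.~Graham, Equivariant intersection theory. \emph{Invent. Math.} 131 (1998), 595--634.

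\bibitem{Fiammengo} E.~Fiammengo, Hypersurfaces that are far from ruled. arXiv:2611.22972.

\bibitem{Fulton} W.~Fulton, \emph{Intersection theory}, second edition. Springer, 1998.

\bibitem{HMP} J.~Harris, B.~Mazur and R.~Pandharipande, Hypersurfaces of low degree. \emph{Duke Math. J.} 95 (1998), 125--160.

\bibitem{Hotchkiss} J.~Hotchkiss, The rationality problem for hypersurfaces of degree at least five. arXiv:2610.10509.

\bibitem{Kollar95} J.~Koll\'ar, Nonrational hypersurfaces. \emph{J. Amer. Math. Soc.} 8 (1995), 241--249.

\bibitem{KollarBook} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}. Springer, 1996.

\bibitem{LS} J.~Lange and S.~Schreieder, On the rationality problem for low degree hypersurfaces. arXiv:2409.12834.

\bibitem{LZ} J.~Lange and G.~Zhang, Torsion order and irrationality of complete intersections. arXiv:2510.24258.

\bibitem{Matsusaka} T.~Matsusaka, Algebraic deformations of polarized varieties. \emph{Nagoya Math. J.} 31 (1968), 185--245.

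\bibitem{Merkurjev} A.~Merkurjev, Versal torsors and retracts. \emph{Transform. Groups} 25 (2020).

\bibitem{Milnor} J.~Milnor, \emph{Singular points of complex hypersurfaces}. Ann. of Math. Studies 61, Princeton University Press, 1968.

\bibitem{Mori} S.~Mori, On a generalization of complete intersections. \emph{J. Math. Kyoto Univ.} 15 (1975), 619--646.

\bibitem{Ohm} J.~Ohm, The ruled residue theorem for simple transcendental extensions of valued fields. \emph{Proc. Amer. Math. Soc.} 89 (1983), 16--18.

\bibitem{Sch19} S.~Schreieder, Stably irrational hypersurfaces of small slopes. \emph{J. Amer. Math. Soc.} 32 (2019), 1171--1199.

\bibitem{Sch21} S.~Schreieder, Torsion orders of Fano hypersurfaces. \emph{Algebra Number Theory} 15 (2021), 241--270.

\end{thebibliography}

\end{document}
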